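# Sharp heat kernel estimates on compact symmetric spaces and for arbitrary root systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove matching upper and lower bounds for the heat kernel of compact Riemannian symmetric spaces of any rank, uniformly up to the cut locus. More generally, we determine the invariant Dunkl and Heckman–Opdam heat kernels of every root system up to constant factors. This proves two conjectures of Graczyk and Sawyer on spherical functions, and it gives optimal bounds for the Dunkl kernel of every finite reflection group. The starting point is the method of Kerkyacharian, Petrushev and Xu, which obtains Gaussian bounds by treating an operator as a weighted Laplacian on a convex domain.

## 1. Results

We write $f\asymp g$ if $f/g$ lies between two positive constants. Unless stated otherwise, constants depend only on the space, or on the root system and its multiplicities.

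Let $X$ be a simply connected compact Riemannian symmetric space with base point $o$. Let $R_+$ be its positive restricted roots, with multiplicities $m_\alpha$. They are normalized so that the nonzero eigenvalues of the Jacobi operator in the direction $x$ are among the numbers $\alpha(x)^2$. Up to the isotropy group of $o$, each point of $X$ is $\operatorname{Exp}x$ for a unique $x$ in the closed alcove $\{0\le\alpha(x)\le\pi\ \forall\alpha\in R_+\}$. Its distance from $o$ is $|x|$.

**Theorem 1.** *For $0<t\le1$ and $x$ in the closed alcove, the heat kernel of $X$ satisfies*
$$H_t(o,\operatorname{Exp}x)\asymp t^{-\dim X/2}\,e^{-|x|^2/4t}\prod_{\alpha\in R_+}\big(t+\pi-\alpha(x)\big)^{-m_\alpha/2}.$$

For $t\ge1$ one has $H_t\asymp1$. An arbitrary compact symmetric space is covered by some $X\times\mathbb R^m$, so summing over the deck group gives matching bounds for it too.

Now let $R$ be a root system in $\mathbb R^n$, either reduced or crystallographic. Let $W$ be its reflection group, $\mathcal C$ the open positive chamber, and $R_+^0$ the set of indivisible positive roots. Write $\alpha(x)=\langle\alpha,x\rangle$. Let $k:R\to\mathbb R$ be $W$-invariant, with $k_{2\alpha}=0$ if $2\alpha\notin R$, and put
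$$\gamma=\sum_{\alpha\in R_+}k_\alpha,\qquad \rho=\sum_{\alpha\in R_+}k_\alpha\alpha,\qquad \kappa_\alpha=k_\alpha+k_{2\alpha}.$$
We consider three weighted domains $(\Omega,\delta)$.

- **Flat case.** $\Omega=\mathcal C$ and $\delta=\prod_{R_+}|\alpha|^{2k_\alpha}$.
- **Compact case.** $R$ is crystallographic and spans $\mathbb R^n$, $\Omega=\{0<\alpha<\pi\ \forall\alpha\in R_+\}$, and $\delta=\prod_{R_+}|\sin\alpha|^{2k_\alpha}$.
- **Hyperbolic case.** $R$ is crystallographic, $k>0$, $\Omega=\mathcal C$, and $\delta=\prod_{R_+}|\sinh\alpha|^{2k_\alpha}$.

In the first two cases we assume only that $\delta$ is locally integrable on $\mathbb R^n$, so negative multiplicities are allowed.

Let $p_t(x,y)$ be the Neumann heat kernel of $L=\Delta+\nabla\log\delta\cdot\nabla$ on $L^2(\Omega,\delta\,dx)$. For $k\ge0$ this is the usual invariant Dunkl or Heckman–Opdam heat kernel (see §2.2). Put $g_t(x,y)=t^{-n/2}e^{-|x-y|^2/4t}$.

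**Theorem 2.** *Let $x,y\in\overline\Omega$.*

*(a) In the flat case, for all $t>0$,*
$$p_t(x,y)\asymp g_t(x,y)\prod_{\alpha\in R_+}\big(t+\alpha(x)\alpha(y)\big)^{-k_\alpha}.$$

*(b) In the compact case, for $0<t\le1$,*
$$p_t(x,y)\asymp g_t(x,y)\prod_{\alpha\in R_+}\big(t+\alpha(x)\alpha(y)\big)^{-k_\alpha}\big(t+(\pi-\alpha(x))(\pi-\alpha(y))\big)^{-k_\alpha}.$$

*(c) In the hyperbolic case, for all $t>0$, with $b_\alpha=(1+\alpha(x))(1+\alpha(y))$,*
$$p_t(x,y)\asymp g_t(x,y)\,e^{-t|\rho|^2-\rho(x+y)}\prod_{\alpha\in R_+^0}\frac{b_\alpha\,(t+b_\alpha)^{\kappa_\alpha-1}}{(t+\alpha(x)\alpha(y))^{\kappa_\alpha}}.$$

For $R$ reduced and $k\ge0$, let $E(x,y)>0$ be the Dunkl kernel [R], and put $J(x,y)=|W|^{-1}\sum_wE(x,wy)$. In the hyperbolic case, let $F_\lambda$ be the Heckman–Opdam hypergeometric function. It satisfies $F_\lambda(0)=1$ and $LF_\lambda=(\langle\lambda,\lambda\rangle-|\rho|^2)F_\lambda$. For $k_\alpha=m_\alpha/2$ it is Harish-Chandra's spherical function.

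**Theorem 3.** *Uniformly in $x,\lambda\in\overline{\mathcal C}$,*
$$J(x,\lambda)\asymp e^{\lambda(x)}\prod_{\alpha\in R_+}\big(1+\alpha(\lambda)\alpha(x)\big)^{-k_\alpha},$$
$$F_\lambda(x)\asymp e^{(\lambda-\rho)(x)}\prod_{\alpha\in R_+^0}\frac{1+\alpha(x)}{(1+\alpha(\lambda)\alpha(x))^{\kappa_\alpha}}\left(\frac{1+\alpha(\lambda)(1+\alpha(x))}{1+\alpha(\lambda)}\right)^{\kappa_\alpha-1}.$$

Write $w\sim w'$ if $w'=s_\alpha w$ for some root $\alpha$, where $s_\alpha$ is the reflection in $\alpha^\perp$. For $x,y\in\overline{\mathcal C}$ define
$$\Lambda_w(x,y)=\max_{w=w_0\sim w_1\sim\dots\sim w_m=e}\ \prod_{j=0}^{m-1}\frac1{1+\langle x,y-w_jy\rangle}.$$
Every factor is at most $1$, so the maximum is attained on one of the finitely many paths without repetitions.

**Theorem 4.** *Let $R$ be reduced and $k>0$. For $x,y\in\overline{\mathcal C}$ and $w\in W$,*
$$E(x,wy)\asymp e^{\langle x,y\rangle}\,\Lambda_w(x,y)\prod_{\alpha\in R_+}\big(1+\alpha(x)\alpha(y)\big)^{-k_\alpha}.$$

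This also determines the full Dunkl heat kernel, which by [R] equals
$$c\,t^{-n/2-\gamma}e^{-(|x|^2+|y|^2)/4t}E(x/2t,y).\tag{1}$$

### Previous results and what is new

**Compact spaces.** Nowak, Sjögren and Szarek proved Theorem 1 for spheres [NSS1] and then in rank one [NSS2]. Theorem 2(b) in rank one is their estimate of the Jacobi heat kernel [NSS2, NSS3]. For the ball and simplex see [NSS2, Ha]. In higher rank, the general results known to me are Gaussian bounds that do not match [LY] and pointwise asymptotics [M]. Theorems 1 and 2(b) remove the rank restriction.

**The hyperbolic heat kernel.** The case $y=0$ of Theorem 2(c) is due to Anker–Ji [AJ] and Anker–Ostellari [AO] for symmetric spaces, and to Schapira [S] for all $k>0$. The problem in both variables is raised in [S, §5.2] and [GS4]. It was solved in the complex case of type $A$ [GS1] and, recently, in rank one by Plewa [P]. Theorem 2(c) solves it in general.

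**Spherical functions.** The two estimates of Theorem 3 are Conjecture 1.1 of [GS2] and Conjecture 1.1 of [GS3]. Graczyk and Sawyer proved them in type $A$ and in rank one. Bounds for $F_\lambda$ with constants depending on $\lambda$ are in [S, NPP].

**The Dunkl kernel.** Anker and Trojan [AT] obtained optimal bounds for dihedral groups and left the general case open. For general $W$, Dziubański and Hejna [DH] obtained heat kernel bounds with different constants in the two exponentials. The factor $\Lambda_w$ is modelled on their sums over sequences of reflections.

The non-invariant Heckman–Opdam kernels are not treated here.

### Method

Kerkyacharian, Petrushev and Xu [KPX] use a Green formula to identify an operator with a weighted Neumann Laplacian on a convex set. They then apply a theorem of Gyrya and Saloff-Coste [GSC]. We do the same for alcoves and chambers, in the hyperbolic case after the ground state transform of [ABJ]. This gives Theorem 2 when $Q=|x-y|^2/t$ is bounded.

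For large $Q$, we compare the kernel with that of a root system having fewer walls. We repeatedly shorten the segment $[x,y]$, localizing the semigroup identity near an intermediate point as in Molchanov's method [M]. Each step changes the ratio of the two kernels by $O(1/Q)$. Since $Q$ runs through a geometric progression, the errors are summable.

## 2. Weighted convex domains

### 2.1. Models

From [S, Lemma 3.1, Corollary 3.1, Theorem 3.1] we use that $F_\lambda>0$ for real $\lambda$, and that
$$|F_\lambda(x)|\le F_0(x)e^{\max_w\langle w\operatorname{Re}\lambda,x\rangle},\qquad F_0(x)\asymp e^{-\rho(x)}\prod_{R_+^0}(1+\alpha(x))\quad(x\in\overline{\mathcal C}).\tag{2}$$

To each case we attach a *model* $(\Omega,\varphi,\mathcal A)$. Here $\mathcal A$ is a finite family of affine functions $a$, each with an exponent $k_a$.

- Flat: $\varphi=\delta^{1/2}$, and $\mathcal A$ consists of the $\alpha\in R_+$, with exponents $k_\alpha$.
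- Compact: $\varphi=\delta^{1/2}$, and $\mathcal A$ consists of $\alpha$ and $\pi-\alpha$ for $\alpha\in R_+$, both with exponent $k_\alpha$.
- Hyperbolic: $\varphi=\delta^{1/2}F_0$, and $\mathcal A$ consists of $\alpha$ and $1+\alpha$ for $\alpha\in R_+^0$, with exponents $\kappa_\alpha$ and $1-\kappa_\alpha$.

Call a function *even at* $z\in\overline\Omega$ if near $z$ it extends to a smooth function invariant under the reflections in those hyperplanes $\{a=0\}$, $a\in\mathcal A$, that contain $z$. Every model has three properties.

**(M1)** $\Omega=\{a>0\ \forall a\in\mathcal A\}$, and $\varphi\asymp\prod_{\mathcal A}a^{k_a}$ on $\Omega$.

**(M2)** For each $z\in\overline\Omega$, the function $\varphi/\prod_{a(z)=0}a^{k_a}$ is even and positive at $z$.

**(M3)** With $c_\alpha=k_\alpha(k_\alpha+2k_{2\alpha}-1)|\alpha|^2$, the function $\Delta\varphi/\varphi$ equals, in the three cases respectively,
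$$\sum_{R_+}\frac{c_\alpha}{\alpha^2},\qquad \sum_{R_+}\frac{c_\alpha}{\sin^2\alpha}-|\rho|^2,\qquad \sum_{R_+}\frac{c_\alpha}{\sinh^2\alpha}.$$

Property (M1) follows from (2). Property (M2) follows from the reflection invariance of $\delta$ and $F_0$. Property (M3) is the standard conjugation of $L$ to a Calogero–Moser operator [HS, Part I, Theorem 2.1.1], [R], combined with $LF_0=-|\rho|^2F_0$.

Put $d\mu=\varphi^2dx$ on $\Omega$, and $\mathcal L=\Delta+2\nabla\log\varphi\cdot\nabla$. The Neumann form is $\int|\nabla f|^2d\mu$, with domain
$$\mathcal F=\{f\in W^{1,2}_{\rm loc}(\Omega):\ f,|\nabla f|\in L^2(\mu)\}.$$
Let $P_t$ be its semigroup and $q_t$ its kernel with respect to $\mu$.

### 2.2. Identification of the operator

**Lemma 5.** *Let $\psi\in W^{1,1}_{\rm loc}(\Omega)$ vanish outside a compact set $S\subset\overline\Omega$, with $\psi,|\nabla\psi|\in L^1(\mu)$. Let $f$ be even at every point of $S$. Then $\mathcal Lf$ is bounded on $S\cap\Omega$, and*
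$$\int\nabla f\cdot\nabla\psi\,d\mu=-\int\psi\,\mathcal Lf\,d\mu.$$

*Proof.* Evenness gives $|\nabla a\cdot\nabla f|\le Ca$ on $S$ for each $a\in\mathcal A$. With (M2), this bounds $\mathcal Lf$.

Put $\eta_\epsilon=\prod_a\min\{1,(a/\epsilon-1)_+\}$. The formula holds for $\eta_\epsilon\psi$, which has compact support in $\Omega$. The functions $\nabla\eta_\epsilon\cdot\nabla f$ are uniformly bounded on $S$ and tend to $0$ pointwise in $\Omega$. Let $\epsilon\to0$ and use dominated convergence. ∎

Let $\mathcal D$ be the space of smooth functions on $\mathbb R^n$ that are invariant under the reflections in the walls of $\Omega$ and have compact support in $\overline\Omega$. By Lemma 5, whose proof applies also to the weight $\delta$, the Neumann operators extend $\mathcal L|_{\mathcal D}$ and $L|_{\mathcal D}$.

For $k\ge0$, the operator $L|_{\mathcal D}$ is essentially self-adjoint. In the compact case, $\mathcal D$ contains an orthogonal basis of eigenfunctions, the Heckman–Opdam polynomials [HS]. In the other cases, the Dunkl or Heckman–Opdam transform turns $L$ into multiplication by a real polynomial and maps $\mathcal D$ onto a dense subspace of the invariant Schwartz functions [R, O].

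Thus, as in [KPX], $p_t$ is the classical kernel. In the hyperbolic case, $\mathcal L=F_0^{-1}(L+|\rho|^2)F_0$ and $F_0\mathcal D=\mathcal D$, so
$$p_t(x,y)=e^{-t|\rho|^2}F_0(x)F_0(y)\,q_t(x,y).$$
In the other two cases $p_t=q_t$ by definition. By (2), Theorem 2 is therefore the single assertion
$$q_t(x,y)\asymp G_t(x,y):=g_t(x,y)\prod_{a\in\mathcal A}\big(t+a(x)a(y)\big)^{-k_a}.\tag{3}$$
In the compact case, statements involving $G_t$ are understood for $t\le1$.

It is convenient to normalize with respect to Lebesgue measure. Put
$$K_t(x,y)=\varphi(x)\varphi(y)q_t(x,y),\qquad \Gamma_t(x,y)=\varphi(x)\varphi(y)G_t(x,y).$$
Then $K_{s+t}(x,y)=\int_\Omega K_s(x,z)K_t(z,y)\,dz$.

### 2.3. Reductions

A *reduction* of a model is a second model $(\Omega',\varphi',\mathcal A')$ of one of the following two kinds. Objects attached to it carry a prime.

*Flat and hyperbolic cases.* Take the model of the same type for $R_I=R\cap\operatorname{span}I$, where $I$ is a proper subset of the simple roots.

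*Compact case.* Take a vertex $v$ of $\overline\Omega$, and set $\mathcal A'=\{a\in\mathcal A:a(v)=0\}$ and $\varphi'=\prod_{\mathcal A'}a^{k_a}$. This is the flat model, centred at $v$, of the root system $R_v=\{\alpha\in R:\alpha(v)\in\pi\mathbb Z\}$.

The flat weights obtained in this way are locally integrable. Indeed, each is homogeneous about a point near which it is comparable to $\delta$. That point is the vertex $v$, or a point at which exactly the roots of $R_I$ vanish.

In the compact case we shall use the following fact:
$$\text{each }y\in\overline\Omega\text{ has a vertex }v\text{ such that }a(y)\ge c\text{ for all }a\in\mathcal A\text{ with }a(v)\ne0.\tag{4}$$
To see this, write $y$ as a convex combination of the vertices and take the vertex with the largest coefficient.

For any reduction, put
$$\mathcal B=\mathcal A\setminus\mathcal A',\qquad d(z)=\min_{a\in\mathcal B}\frac{a(z)}{|\nabla a|},\qquad h=\frac\varphi{\varphi'}.$$
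The function $d$ is concave and $1$-Lipschitz, and $\Omega=\Omega'\cap\{d>0\}$. By (M1), $h\asymp\prod_{\mathcal B}a^{k_a}$. By (M2), $h$ is even and positive at every point of $\overline\Omega\cap\{d>0\}$. Finally, (M3) gives
$$U:=\frac{\mathcal L'h}h=\frac{\Delta\varphi}\varphi-\frac{\Delta\varphi'}{\varphi'},\qquad |U|\le\frac C{d^2}\quad\text{on }\Omega.\tag{5}$$
In the flat and hyperbolic cases this holds because the terms from $R_I$ cancel. In the compact case, use that $d$ is bounded on $\Omega$ and that $|\sin^{-2}s-s^{-2}|\le C(\pi-s)^{-2}$ on $(0,\pi)$.

### 2.4. Gaussian bounds

Let $V(x,r)=\mu(B(x,r)\cap\Omega)$.

**Lemma 6.** *For $x\in\overline\Omega$ and $r>0$ (with $r\le1$ in the compact case),*
$$V(x,r)\asymp r^n\prod_{\mathcal A}(r+a(x))^{2k_a}.$$
*In particular, $\mu$ is doubling.*

*Proof.* The domain $\Omega$ is a convex cone or a bounded convex set. So $B(x,r)\cap\Omega$ contains a ball of radius $cr$ at distance at least $cr$ from $\partial\Omega$. On that ball $a\asymp r+a(x)$ for all $a\in\mathcal A$. This proves the lower bound.

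In the hyperbolic case, the upper bound holds because $s^\kappa(1+s)^{1-\kappa}$ is increasing in $s$ for $\kappa>0$.

In the flat case, let $I$ be the set of simple roots with $\alpha(x)\le2r|\alpha|$. Choose $v$ with $|v-x|\le Cr$ at which all roots of $I$ vanish. A positive root $\beta\notin R_I$ satisfies $\beta\ge cr$ on $B(x,r)\cap\Omega$, and hence $\beta\asymp r+\beta(x)$ there. A positive root $\beta\in R_I$ satisfies $r+\beta(x)\asymp r$. By homogeneity and local integrability,
$$\int_{B(v,(C+1)r)}\prod_{\beta\in R_I\cap R_+}|\beta|^{2k_\beta}\,dz=C'r^n\prod_{\beta\in R_I\cap R_+}r^{2k_\beta}.$$
This proves the upper bound.

In the compact case, (4) reduces small radii to the flat case. For the remaining radii both sides are comparable to $1$. ∎

We use the following special case of [GSC, Theorem 3.34]; see also [KPX, §2.1.3].

> Let $\Omega\subset\mathbb R^n$ be a convex inner uniform domain. Let $w>0$ be a smooth weight such that $w\,dx$ is doubling on $\Omega$, and such that $\sup_Bw\le C\inf_Bw$ for all balls $B=B(x,r)$, $x\in\Omega$, with $\operatorname{dist}(x,\partial\Omega)\ge2r$. Then the Neumann heat kernel is continuous on $\overline\Omega\times\overline\Omega$. It is bounded above and below by expressions of the form $c_1V(x,\sqrt t)^{-1}e^{-c_2|x-y|^2/t}$.

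Bounded convex domains are inner uniform [KPX]. So is a chamber: fix a unit vector $e_0\in\mathcal C$ and join $x$ to $y$ through $x+|x-y|e_0$ and $y+|x-y|e_0$. The conditions on $w=\varphi^2$ follow from (M1) and Lemma 6.

**Lemma 7.** *Put $Q=|x-y|^2/t$. For some $N$,*
$$\frac{c\,e^{-CQ}}{V(x,\sqrt t)}\le q_t(x,y)\le\frac{C(1+Q)^Ne^{-Q/4}}{V(x,\sqrt t)},\tag{6}$$
$$c(1+Q)^{-N}\le G_t(x,y)\,V(x,\sqrt t)\,e^{Q/4}\le C(1+Q)^N.\tag{7}$$
*In particular, (3) holds on any set where $Q$ is bounded.*

*Proof.* In (6), only the exponent $1/4$ needs proof, and we may assume $Q\ge4$. We use Davies' inequality [D]: for bounded Lipschitz $\psi$,
$$\|e^\psi P_te^{-\psi}\|_{2\to2}\le e^{t\|\nabla\psi\|_\infty^2}.$$
Put $\ell=|x-y|$, $s=t/Q$ and $\psi(z)=\frac\ell{2t}\min\{|z-x|,\ell\}$. Then $s\|\nabla\psi\|_\infty^2=1/4$. So the Gaussian upper bound and doubling give
$$\|e^\psi q_s(x,\cdot)\|_2\le CV(x,\sqrt s)^{-1/2},\qquad\|e^{-\psi}q_s(y,\cdot)\|_2\le Ce^{-Q/2}V(y,\sqrt s)^{-1/2}.$$
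Hence
$$q_t(x,y)=\langle P_{t-2s}q_s(x,\cdot),q_s(y,\cdot)\rangle\le Ce^{-Q/4}\big(V(x,\sqrt s)V(y,\sqrt s)\big)^{-1/2},$$
and doubling gives (6).

Since $|a(x)-a(y)|^2\le CQt$, the ratio of $t+a(x)a(y)$ to $t+a(x)^2$ lies between $c/(1+Q)$ and $C(1+Q)$. With Lemma 6 this gives (7). ∎

**Lemma 8.** *Fix $\sigma,\tau>0$ with $\sigma+\tau=1$. Put $y^*=x+\sigma(y-x)$ and $Q=|x-y|^2/t$. For some $N$ and all $s\ge0$,*
$$\int_{\{z\in\Omega:\,|z-y^*|\ge s\sqrt t\}}K_{\sigma t}(x,z)K_{\tau t}(z,y)\,dz\le C_\tau(1+Q)^Ne^{-s^2/2}\,\Gamma_t(x,y).$$

*Proof.* Put $u=|z-y^*|/\sqrt t$. Then
$$\frac{|x-z|^2}{4\sigma t}+\frac{|z-y|^2}{4\tau t}=\frac Q4+\frac{u^2}{4\sigma\tau}\ge\frac Q4+u^2.$$
By (6) and doubling,
$$q_{\sigma t}(x,z)q_{\tau t}(z,y)\le\frac{C_\tau(1+Q)^{2N}(1+u^2)^{2N}e^{-Q/4-u^2}}{V(x,\sqrt t)V(y,\sqrt t)}.$$
Doubling also gives
$$\int_{u\ge s}(1+u^2)^{2N}e^{-u^2}d\mu\le Ce^{-s^2/2}V(y^*,\sqrt t)\le Ce^{-s^2/2}(1+Q)^{N'}V(y,\sqrt t).$$
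Apply (7) and enlarge $N$. ∎

## 3. Local comparison with a reduction

Fix a model and a reduction of it.

**Lemma 9.** *There is $\varepsilon\in(0,1/16)$ with the following property. Let $y,z\in\Omega$ and $r=d(y)$. If $|z-y|\le\varepsilon r$ and $t\le\varepsilon^2r^2$, then*
$$\left|\log\frac{K_t(y,z)}{K'_t(y,z)}\right|\le\frac{Ct}{r^2}.$$

*Proof.* Let $B=B(y,r/2)$. Then $\Omega\cap B=\Omega'\cap B$. On this set $h\asymp h(y)$, and $|U|\le Cr^{-2}$ by (5). By doubling, $V(y,r)\asymp h(y)^2V'(y,r)$.

Let $T_s$ be the semigroup of $\mathcal L'-U\mathbf 1_B$ on $L^2(\mu')$. On nonnegative functions, Trotter's formula gives
$$e^{-Cs/r^2}P_s'\le T_s\le e^{Cs/r^2}P_s'.\tag{8}$$
Take nonnegative $f_1,f_2\in C_c^\infty(\Omega\cap B(y,r/16))$ with $\int f_i\,d\mu=1$. On $\Omega\cap B$ put
$$u_1(s)=P_sf_1,\qquad u_2(s)=h^{-1}T_s(hf_2).$$

*Step 1: both functions solve the same equation in $B$.* We claim that for every $\psi\in\mathcal F$ vanishing outside a compact subset of $B$,
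$$\int\psi\,\partial_su_i\,d\mu=-\int\nabla u_i\cdot\nabla\psi\,d\mu.\tag{9}$$
For $u_1$ this is the definition of $P_s$. For $u_2$, the left side equals
$$-\int\nabla(hu_2)\cdot\nabla(h\psi)\,d\mu'-\int Uu_2\psi\,d\mu.$$
We have
$$\nabla(hu_2)\cdot\nabla(h\psi)=h^2\nabla u_2\cdot\nabla\psi+\nabla h\cdot\nabla(hu_2\psi).$$
By Lemma 5 for the reduction, the last term has $\mu'$-integral $-\int Uu_2\psi\,d\mu$. This proves (9).

*Step 2: both functions are small on an annulus.* Let $A=\{r/8<|\cdot-y|<r/2\}$. By (6) for both models, (8), and doubling,
$$0\le u_i(s)\le CV(y,r)^{-1}e^{-cr^2/t}\quad\text{on }A\cap\Omega,\qquad0\le s\le t.\tag{10}$$
Choose a smooth cutoff $\chi$ equal to $1$ on $B(y,r/4)$ and supported in $B(y,r/3)$. Choose a smooth cutoff $\eta$ supported in $A$ and equal to $1$ on $\operatorname{supp}\nabla\chi$. Both gradients can be taken at most $C/r$.

Testing (9) with $\eta^2u_i$, and using $\eta f_i=0$, gives Caccioppoli's inequality
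$$\int_0^t\!\!\int\eta^2|\nabla u_i|^2\,d\mu\,ds\le4\int_0^t\!\!\int|\nabla\eta|^2u_i^2\,d\mu\,ds.\tag{11}$$

*Step 3: comparison.* By (9),
$$\frac d{ds}\int\chi\,u_1(s)u_2(t-s)\,d\mu=\int\nabla\chi\cdot\big(u_1(s)\nabla u_2(t-s)-u_2(t-s)\nabla u_1(s)\big)\,d\mu.$$
Integrate over $[0,t]$ and use Cauchy–Schwarz, (10) and (11). This yields
$$\left|\int u_1(t)f_2\,d\mu-\int f_1u_2(t)\,d\mu\right|\le\frac{Ct}{r^2}\,\frac{e^{-2cr^2/t}}{V(y,r)}.\tag{12}$$
By (6), $q_t(y,z)\ge c'V(y,r)^{-1}e^{-C\varepsilon^2r^2/t}$. So for small $\varepsilon$, the right side of (12) is at most $Ctr^{-2}q_t(y,z)$.

Now let $f_1$ and $f_2$ concentrate at $y$ and $z$. The first integral in (12) tends to $q_t(y,z)$. By (8), every limit point of the second lies within a factor $e^{\pm Ct/r^2}$ of $q_t'(y,z)/(h(y)h(z))$. Since $K_t/K_t'=h(y)h(z)q_t/q_t'$ and $t/r^2\le\varepsilon^2$ is small, the lemma follows. ∎

## 4. Comparison along a segment

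**Proposition 10.** *Suppose (3) holds for the reduction. Let $c_0\in(0,1]$. Then (3) holds for the original model at all $x,y\in\Omega$ with $d(y)\ge c_0|x-y|$, with constants depending also on $c_0$.*

*Proof.* Put $\ell=|x-y|$, $Q=\ell^2/t$, $\tau=\varepsilon c_0/8$ and $\sigma=1-\tau$. Let $Q_*$ be a large constant, to be fixed below. By Lemma 7 we may assume $Q>Q_*$. Define
$$t_j=\sigma^jt,\qquad\ell_j=\sigma^j\ell,\qquad Q_j=\ell_j^2/t_j=\sigma^jQ,\qquad y_j=x+\sigma^j(y-x).$$
Let $m$ be the first index with $Q_m\le Q_*$. For $0\le j\le m$ put
$$\theta_j=\sum_{i<j}Q_i^{-1/4},\qquad B_j=\{z\in\Omega':|z-y_j|\le\theta_j\ell_j\}.$$
Thus $B_0=\{y\}$, and $\theta_m\le Q_*^{-1/4}/(1-\sigma^{1/4})$. Take $Q_*$ so large that
$$\theta_m\le c_0/2,\qquad\sigma Q_*\ge1,\qquad Q_*^{-1/4}\le\tau,\qquad Q_*\ge4/(\varepsilon c_0)^2.$$
In particular, $Q_j\ge1$ for all $j\le m$. The constants in Steps 1 and 2 do not depend on $Q_*$.

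*Step 1: the predicted ratio is essentially constant.* By concavity, $d(y_j)\ge\sigma^jd(y)\ge c_0\ell_j$. Hence
$$d(z)\ge c_0\ell_j/2,\qquad|z-x|\le2\ell_j\qquad(z\in B_j).\tag{13}$$
In particular, $B_j\subset\Omega$.

Let $a\in\mathcal B$ and $z\in B_j$. By (13), $a(z)\asymp a(x)+\ell_j$. With $\xi_a=a(x)\ell/t$, this gives
$$a(x)a(z)/t_j\asymp\xi_a^2/Q_j+\xi_a.$$
Since $Q_j\ge1$, we have $\min\{1,a(x)a(z)/t_j\}\asymp\min\{1,\xi_a\}$. Therefore, uniformly in $j\le m$ and $z\in B_j$,
$$\frac{\Gamma_{t_j}(x,z)}{\Gamma'_{t_j}(x,z)}\asymp\prod_{a\in\mathcal B}\left(\frac{a(x)a(z)}{t_j+a(x)a(z)}\right)^{k_a}\asymp\Theta:=\prod_{a\in\mathcal B}\min\{1,\xi_a\}^{k_a}.$$
As $K'\asymp\Gamma'$ by hypothesis,
$$\Gamma_{t_j}(x,z)\asymp\Theta\,K'_{t_j}(x,z)\qquad(z\in B_j).\tag{14}$$

Let $M_j^+$ and $M_j^-$ be the supremum and infimum over $z\in B_j$ of
$$\frac{K_{t_j}(x,z)}{\Theta K'_{t_j}(x,z)}.$$
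By (14), it suffices to prove $M_0^\pm\asymp1$.

*Step 2: a recursion.* Let $j<m$ and $z\in B_j$. Put $z^*=x+\sigma(z-x)$ and
$$Z=\{\zeta\in\Omega':|\zeta-z^*|\le Q_j^{-1/4}\ell_{j+1}\}.$$
Since $|z^*-y_{j+1}|\le\theta_j\ell_{j+1}$, we have $Z\subset B_{j+1}\subset\Omega$. For $\zeta\in Z$, (13) gives
$$|\zeta-z|\le3\tau\ell_j\le\varepsilon d(z),\qquad\frac{\tau t_j}{d(z)^2}\le\frac4{c_0^2Q_j}\le\varepsilon^2.$$
So by Lemma 9,
$$e^{-C/Q_j}\le\frac{K_{\tau t_j}(\zeta,z)}{K'_{\tau t_j}(\zeta,z)}\le e^{C/Q_j}\qquad(\zeta\in Z).\tag{15}$$

The radius of $Z$ is $\sigma Q_j^{1/4}\sqrt{t_j}$, and $|x-z|^2/t_j\le4Q_j$. Apply Lemma 8 to both models. Using $Q_j^Ne^{-\sigma^2\sqrt{Q_j}/2}\le C/Q_j$ and (14), we get
$$\int_{\Omega\setminus Z}K_{t_{j+1}}(x,\zeta)K_{\tau t_j}(\zeta,z)\,d\zeta\le\frac C{Q_j}\,\Theta K'_{t_j}(x,z),$$
$$\int_{\Omega'\setminus Z}K'_{t_{j+1}}(x,\zeta)K'_{\tau t_j}(\zeta,z)\,d\zeta\le\frac C{Q_j}\,K'_{t_j}(x,z).$$

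Now write the semigroup identity for $t_j=t_{j+1}+\tau t_j$. On $Z$, use (15) and the definition of $M_{j+1}^\pm$. Off $Z$, use the last two inequalities. We obtain
$$M_j^+\le e^{C/Q_j}M_{j+1}^++\frac C{Q_j},\qquad M_j^-\ge e^{-C/Q_j}\Big(1-\frac C{Q_j}\Big)M_{j+1}^-.\tag{16}$$

*Step 3: summation.* Fix $Q_*$ so that also $Q_*\ge2C$, with $C$ as in (16). On $B_m$ we have $|x-z|^2/t_m\le4Q_*$. So Lemma 7 and (14) give $M_m^\pm\asymp1$. Finally,
$$\sum_{j<m}\frac1{Q_j}\le\frac1{\tau Q_*}.$$
Iterating (16) therefore gives $c\le M_0^-\le M_0^+\le C$, with constants independent of $m$. ∎

**Proof of Theorem 2.** By continuity, it suffices to prove (3) for $x,y\in\Omega$.

In the flat and hyperbolic cases we use induction on the rank. In rank zero, $q_t$ is the Euclidean heat kernel. In general, the model is the product of a model on $\operatorname{span}R$ with a Euclidean space, so we may assume that $R$ spans $\mathbb R^n$. By symmetry we may assume $|x|\le|y|$.

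Some simple root $\alpha_0$ satisfies $\alpha_0(y)\ge c|y|\ge c|x-y|/2$. Let $I$ consist of the other simple roots. Every positive root outside $R_I$ contains $\alpha_0$ with a positive coefficient. So the reduction to $R_I$ has $d(y)\ge c_0|x-y|$, with $c_0$ depending only on $R$. Proposition 10 and the induction hypothesis give (3).

In the compact case, choose the vertex given by (4). Since $\Omega$ is bounded, the corresponding reduction has $d(y)\ge c_0|x-y|$. It is a flat model, for which (3) has just been proved. Proposition 10 applies again.

In each case there are only finitely many reductions, so the constants are uniform. ∎

**Proof of Theorem 1.** Take the compact case with $k_\alpha=m_\alpha/2$. Up to a constant factor, the map $f\mapsto f\circ\operatorname{Exp}$ identifies the isotropy-invariant functions in $L^2(X)$ with $L^2(\Omega,\delta\,dx)$. The radial part of the Laplace–Beltrami operator is $L$. For these facts see [He1, Ch. VII, §8] and [He2, Ch. I, §5 and Ch. II, §3].

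The invariant eigenfunctions on $X$ thus give an orthogonal basis of $L^2(\Omega,\delta\,dx)$ contained in $\mathcal D$. By Lemma 5 they are eigenfunctions of the Neumann operator, with the same eigenvalues. Integrating both kernels against this basis shows that $H_t(o,\operatorname{Exp}x)=c\,p_t(0,x)$. Now apply Theorem 2(b), using $\dim X=n+\sum_{R_+}m_\alpha$. ∎

## 5. Spherical functions: proof of Theorem 3

Averaging (1) over $W$ gives $p_{1/2}(x,\lambda)=c\,e^{-(|x|^2+|\lambda|^2)/2}J(x,\lambda)$. So the first estimate is Theorem 2(a) at $t=1/2$.

In the hyperbolic case,
$$F_\lambda(x)=e^{-t(\langle\lambda,\lambda\rangle-|\rho|^2)}\int_{\mathcal C}p_t(x,y)F_\lambda(y)\delta(y)\,dy.\tag{17}$$
For imaginary $\lambda$, this is the spectral description of $p_t$ [S, §5]. By (2) and the Gaussian decay of $p_t$, both sides are entire in $\lambda$. So (17) holds for all $\lambda$.

Fix $x,\lambda\in\overline{\mathcal C}$, and let $Y_t=\{y\in\mathcal C:|y-2t\lambda|\le t^{2/3}\}$. For $t\ge1$, Theorem 2(c) and (2) bound the integrand of (17), including the exponential prefactor, by
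$$C_{x,\lambda}(t+|y|)^Ne^{-|y-x-2t\lambda|^2/4t}.$$
So the contribution of $\mathcal C\setminus Y_t$ tends to $0$ as $t\to\infty$. The same is true with $x$ replaced by $0$.

Let $\Phi_t(x,y)$ denote the right side of Theorem 2(c). As $t\to\infty$, uniformly for $y\in Y_t$, the ratio $\Phi_t(x,y)/\Phi_t(0,y)$ tends to
$$\Psi=e^{(\lambda-\rho)(x)}\prod_{\alpha\in R_+^0}\frac{1+\alpha(x)}{(1+2\alpha(\lambda)\alpha(x))^{\kappa_\alpha}}\left(\frac{1+2\alpha(\lambda)(1+\alpha(x))}{1+2\alpha(\lambda)}\right)^{\kappa_\alpha-1}.$$
Hence $p_t(x,y)\asymp\Psi\,p_t(0,y)$ on $Y_t$ for all large $t$. The constants here come from Theorem 2 and do not depend on $x$ or $\lambda$.

Insert this into (17), use $F_\lambda>0$, and let $t\to\infty$. We get $F_\lambda(x)\asymp\Psi F_\lambda(0)=\Psi$. Removing the factors $2$ changes only the constants. ∎

## 6. The Dunkl kernel: proof of Theorem 4

We combine Theorem 3 with the Dunkl equations along a ray, which are also the starting point of [AT]. Fix $x,y\in\overline{\mathcal C}$. Put $\nu=|R_+|$ and
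$$D(w)=\langle x,y-wy\rangle,\qquad b(w)=\frac1{1+D(w)},\qquad\Pi=\prod_{R_+}(1+\alpha(x)\alpha(y))^{-k_\alpha}.$$

If $w\ne e$, choose $\alpha\in R_+$ with $w^{-1}\alpha$ negative. Then $s_\alpha w$ is shorter than $w$, and
$$D(w)-D(s_\alpha w)=-2\alpha(x)\alpha(wy)/|\alpha|^2\ge0.$$
So every $w$ is joined to $e$ by a path of at most $\nu$ steps along which $D$ does not increase. Call such a path *descending*.

Let $u_w(r)=e^{-r\langle x,y\rangle}E(rx,wy)>0$. The Dunkl equations and the identity $E(s_\alpha x,y)=E(x,s_\alpha y)$ give
$$u_w'=-\Big(D(w)+\frac\gamma r\Big)u_w+\frac1r\sum_{R_+}k_\alpha u_{s_\alpha w}.\tag{18}$$
Integrating from $r/2$ to $r$,
$$u_w(r)=2^{-\gamma}e^{-rD(w)/2}u_w(r/2)+\sum_{R_+}k_\alpha\int_{r/2}^r\Big(\frac sr\Big)^\gamma e^{-(r-s)D(w)}u_{s_\alpha w}(s)\,\frac{ds}s.$$

Below, $r$ stays in an interval $[r_0,1]$, with $r_0>0$ depending only on $W$. There $\int_{r/2}^re^{-(r-s)D(w)}ds/s\asymp b(w)$ and $e^{-rD(w)/2}\le Cb(w)$. Hence
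$$c\,b(w)\max_{w'\sim w}\ \inf_{[r/2,r]}u_{w'}\ \le\ u_w(r)\ \le\ C\,b(w)\max_{w'\sim w\text{ or }w'=w}\ \sup_{[r/2,r]}u_{w'}.\tag{19}$$
Moreover, Theorem 3 gives
$$\sum_wu_w(r)\asymp\Pi\qquad(r_0/2\le r\le1).\tag{20}$$

*Upper bound.* Starting from $r=1$, apply the upper bound in (19) $m=\nu|W|$ times, and then apply (20). This gives
$$u_w(1)\le C\,\Pi\prod_{j<m}b(w_j),$$
where $w_0=w$ and consecutive $w_j$ are equal or adjacent.

Some element $w_*$ occurs at least $\nu$ times among $w_0,\dots,w_{m-1}$. If its first occurrence is at index $i$, the product is at most
$$b(w_0)\cdots b(w_{i-1})\,b(w_*)^\nu.$$
Delete consecutive repetitions from $w_0,\dots,w_i$, and append a descending path from $w_*$ to $e$. The appended path contributes at most $\nu$ factors, each at least $b(w_*)$. So the displayed product is at most $\Lambda_w(x,y)$.

*Lower bound.* By (20), some $w_0\in W$ has $u_{w_0}(1/2)\ge c\Pi$. By (19) and (20), also $u_{w_0}(1/2)\le Cb(w_0)\Pi$. Hence $D(w_0)\le C$.

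Let $w_0,\dots,w_l=e$ be a descending path. On $[1/2,1]$, equation (18) gives
$$u_{w_0}'\ge-Cu_{w_0},\qquad u_{w_j}'\ge-Cu_{w_j}+c\,u_{w_{j-1}}\quad(1\le j\le l).$$
By induction, $u_{w_j}(r)\ge c\,\Pi\,(r-1/2)^j$. Thus $u_e(1)\ge c\Pi$. Applying this with $rx$ in place of $x$ gives $u_e(r)\ge c\Pi$ for all $0<r\le1$.

Finally, for any $w$, apply the lower bound in (19) along a maximizing path for $\Lambda_w$. Such a path can be taken with fewer than $|W|$ steps. We obtain $u_w(1)\ge c\,\Pi\,\Lambda_w(x,y)$. ∎
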